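\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gb}{\mathsf{b}}
\newcommand{\gc}{\mathsf{c}}

\title[Piecewise projective groups over subrings of $\R$]
{Finitely presented groups of piecewise projective homeomorphisms over subrings of $\R$}
\author{Claude}
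\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a subring of $\R$. We show that the group of piecewise $\PSL_2(A)$ homeomorphisms of the line with breakpoints in the fraction field of $A$ has type $F_\infty$ if $A$ is a finitely generated ring of algebraic numbers, and is not finitely generated otherwise. The same holds for its subgroup of $C^1$ elements. Consequently every finitely generated piecewise projective group of the line with algebraic coefficients lies in one of type $F_\infty$. We also prove that the group generated by Thompson's group $F$ and $t\mapsto t+1/2$ has type $F_\infty$, which answers a question of Lodha and Moore.
\end{abstract}

\maketitle

\section{Introduction}

The von Neumann--Day problem asked whether a nonamenable group must have a nonabelian free subgroup. Ol'shanskii \cite{Ol} gave the first counterexample, and Ol'shanskii and Sapir \cite{OS} the first finitely presented one. Monod \cite{Mon13} later found very concrete counterexamples inside the group $H$ of increasing piecewise projective homeomorphisms of $\R$. This group is torsion free and has no nonabelian free subgroups. Lodha and Moore \cite{LM} then proved that the subgroup $G_0\le H$ generated by $\ga(t)=t+1$ and
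\[
\gb(t)=\begin{cases}
t & t\le 0\\
\frac{t}{1-t} & 0\le t\le \frac12\\
3-\frac1t & \frac12\le t\le 1\\
t+1 & 1\le t
\end{cases}
\qquad\qquad
\gc(t)=\begin{cases}
\frac{2t}{1+t} & 0\le t\le 1\\
t & \text{otherwise}
\end{cases}
\]
is nonamenable and finitely presented. They observed that $\langle t+1/2,\gb\rangle$ is nonamenable as well, and left open whether it is finitely presented.

Both halves of their theorem have since been strengthened. The maps $\ga$ and $\gb$ generate Thompson's group $F$, which OpenAI has recently shown to be nonamenable \cite{OAI} (see also \cite{KL}). Thus every group between $F$ and $H$ is a counterexample, and what remains is to decide which of them are finitely presented. Lodha \cite{Lod} proved that $G_0$ has type $F_\infty$, and Kodama \cite{Kod} introduced $n$-adic analogues of $G_0$. Farley \cite{Far22} proved type $F_\infty$ for groups built from $\PSL_2(\Z)$ and multiplication by $n$ when $n$ is $2$ or $3$, and reported that his method breaks down for $n\ge4$. These arguments depend on explicit rewriting rules such as those for doubling a continued fraction.

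In this article we will settle the question over every ring of coefficients. Let $A$ be a subring of $\R$ containing $1$, with fraction field $K$. Write $\PGL_2^+(A)$ for the group of fractional linear maps given by matrices in $\mathrm{GL}_2(A)$ of positive determinant, and let
\[
\PSL_2(A)\le\Gamma\le\PGL_2^+(A).
\]
Let $\PP(\Gamma)$ be the group of elements of $H$ whose pieces lie in $\Gamma$ and whose breakpoints lie in $K$. Let $\PP^1(\Gamma)$ be its subgroup of $C^1$ elements. For $\Gamma=\PSL_2(A)$, the first of these is the group $H_K(A)$ of \cite{Mon23}. Our main result is the following.

\begin{thm}\label{main}
Let $G$ be $\PP(\Gamma)$ or $\PP^1(\Gamma)$. The following are equivalent:
\begin{enumerate}
\item $G$ is finitely generated;
\item $G$ is finitely presented;
\item $G$ has type $F_\infty$;
\item $A$ is a finitely generated ring and consists of algebraic numbers.
\end{enumerate}
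\end{thm}

For example, this applies to $\Z[1/n]$ for every $n$, to $\Z[\sqrt2]$, and to $\Z[\sqrt[3]{2},1/5]$. Over the rationals we can also restrict the behavior at infinity.

\begin{thm}\label{ends}
Let $A=\Z[1/n]$ and let $E\le\Gamma$ be an infinite cyclic group of translations. The elements of $\PP(\Gamma)$, respectively $\PP^1(\Gamma)$, whose germs at $-\infty$ and $+\infty$ lie in $E$ form a group of type $F_\infty$. The group $G_0$ is one of these groups, and $\langle t+1/2,\gb\rangle$ has index $2$ in another. In particular $\langle t+1/2,\gb\rangle$ has type $F_\infty$.
\end{thm}

\begin{cor}\label{embed}
Every finitely generated subgroup of $H$ whose pieces have algebraic coefficients is contained in a subgroup of $H$ of type $F_\infty$.
\end{cor}

The word ``algebraic'' cannot be removed from the corollary (Remark \ref{sharp}). All of the groups in the two theorems contain $F$, so they are torsion free counterexamples to the von Neumann--Day problem. Their nonamenability is not our contribution: it follows from \cite{OAI}, and for $A\ne\Z$ already from the method of \cite{Mon13}. We do not obtain explicit presentations, and we do not treat sets of breakpoints other than $K$.

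The proof replaces continued fractions by the geometry of numbers, and it borrows from several sources. The subdivisions of Section \ref{arcs} are a form of the Epstein--Penner construction \cite{EP}, and we control them using the Ptolemy relation for Penner's $\lambda$-lengths \cite{Pen}. The complexes of Section \ref{tilings} are modeled on those of Stein \cite{Ste}. The argument of Section \ref{collapse} adapts the collapsing scheme of Brown and Geoghegan \cite{BG}, in the spirit of Farley's theorem on diagram groups over finite semigroups \cite{Far03}.

Section \ref{prelim} fixes notation and proves two general lemmas. In Section \ref{groups} we state a theorem about $S$-arithmetic groups and deduce the results above from it. That theorem is proved in Sections \ref{arcs}--\ref{collapse}.

\section{Preliminaries}\label{prelim}

Groups act on the left. A group has \emph{type $F_n$} if it has a classifying space with finite $n$-skeleton, and \emph{type $F_\infty$} if this holds for all $n$. These properties are shared by a group and its finite index subgroups. By an observation of Thurston, $F=\langle\ga,\gb\rangle$ is the group of all piecewise $\PSL_2(\Z)$ elements of $H$ with rational breakpoints (see \cite{LM,Mon23}).

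Let $K$ be a subfield of $\R$, let $B=K\cup\{\infty\}$, and let $\Gamma\le\PGL_2^+(K)$. For $b\in B$, let $\Gamma_b$ be the stabilizer of $b$, and let $U_b\le\Gamma_b$ consist of the identity and the parabolic elements. Thus $U_b$ is the kernel of the derivative at $b$. We will treat two cases at once. The \emph{break group} $R_b$ is $\Gamma_b$ in the \emph{continuous case} and $U_b$ in the \emph{smooth case}.

For $a,c\in B$, the \emph{arc} $[a,c]$ runs from $a$ to $c$ in the positive direction around the circle $\R\cup\{\infty\}$. If $a=c$, it is the circle cut open at $a$. In particular $I=[-\infty,+\infty]$ is an arc. If $\phi$ is piecewise projective, then $\phi_{x-}$ and $\phi_{x+}$ denote its pieces just before and just after $x$, and we write $\phi_x$ when they agree. An increasing homeomorphism $\phi$ between arcs is \emph{admissible} if it has finitely many pieces, the pieces lie in $\Gamma$, the breakpoints lie in $B$, and $\phi_{b-}^{-1}\phi_{b+}\in R_b$ at each breakpoint $b$. In the smooth case the last condition says that $\phi$ is $C^1$.

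Let $\Theta=\langle t+2,\ t/(1-2t)\rangle$, the principal congruence subgroup of level $2$ in $\PSL_2(\Z)$. We call $\Gamma$ \emph{flexible} if it contains a conjugate of $\Theta$, every $U_b$ is nontrivial, and the break groups generate $\Gamma$.

\begin{lem}\label{extend}
Suppose that $\Gamma$ is flexible. Let $[a,c]$ and $[a',c']$ be arcs, and let $\gamma,\delta\in\Gamma$ satisfy $\gamma a=a'$ and $\delta c=c'$. Then there is an admissible $\phi:[a,c]\to[a',c']$ with $\phi_{a+}=\gamma$ and $\phi_{c-}=\delta$.
\end{lem}

\begin{proof}
Let $L$ be the universal cover of the circle and $\tilde\Gamma$ the group of all lifts of elements of $\Gamma$. For $u\in R_b$, let $\tilde u$ be the lift fixing the points over $b$. We claim that these lifts generate $\tilde\Gamma$. Indeed, if $u=t+2$ and $u'=t/(1-2t)$, then $uu'$ is parabolic and fixes $1$, while $\tilde u\tilde u'$ moves a point over $1$ forward by one full turn. So the generator of the deck group is a product of such lifts, and the claim follows.

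Consider the group of piecewise $\tilde\Gamma$ homeomorphisms of $L$ with finitely many breaks, each of the form $\tilde u$ with $u\in R_b$ at a point over $b$. It contains every map which is the identity to the left of a point over $b$ and equals $\tilde u$ to the right of it. This has two consequences. First, every element of $\tilde\Gamma$ is the germ at the right end of $L$ of a map which is the identity near the left end. Second, the subgroup fixing a left ray $(-\infty,m]$ pointwise has no fixed point to the right of $m$. It can therefore move any point to the right of $m$ arbitrarily far to the right. The same holds with left and right exchanged.

Lift the arcs to intervals in $L$, and lift $\gamma$ and $\delta$ accordingly. After composing with $\gamma^{-1}$ we may assume that $\gamma=1$, so that $a<c$ and $a<\delta c$. Choose $g$ equal to the identity near the left end of $L$ and to $\delta$ near the right end. Choose $a<m_1<m_2<c$ with $m_1<\delta m_2$. Let $h_1$ fix $[m_1,\infty)$ pointwise and move $a$ so far that $g$ is the identity near $h_1a$. Let $h_2$ fix $(-\infty,m_2]$ pointwise and move $c$ so far that $g=\delta$ near $h_2c$. Then
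\[
(\delta h_2^{-1}\delta^{-1})\,h_1^{-1}\,g\,h_1h_2
\]
is the identity near $a$ and equals $\delta$ near $c$. Its restriction to $[a,c]$ is the required map.
\end{proof}

We will use Brown's criterion in the following form.

\begin{lem}\label{dominate}
Let $G$ be a countable group and $\cE$ the universal cover of a countable simplicial $K(G,1)$. Suppose that there is a $G$-map from the skeleton $\cE^{(n)}$ to a free $G$-CW complex $W$ with finitely many orbits of cells in each dimension. Then $G$ has type $F_n$.
\end{lem}

\begin{proof}
We may take the given map $\alpha$ to be cellular. Since $\cE$ is contractible, there is a $G$-map $\beta:W^{(n)}\to\cE$, and $\beta\alpha$ is $G$-homotopic to the inclusion. The image of $\beta$ lies in a cocompact subcomplex $\cE_0$. Given a cocompact subcomplex $\cE_1$, the homotopy keeps $\cE_1^{(n)}$ inside some cocompact $\cE_2\supseteq\cE_0\cup\cE_1$. A cellular sphere of dimension less than $n$ in $\cE_1$ bounds in $\cE^{(n)}$, so its image under $\beta\alpha$ bounds in $\cE_0$. Hence the sphere bounds in $\cE_2$. Thus a filtration of $\cE$ by cocompact subcomplexes is essentially $(n-1)$-connected, and $G$ has type $F_n$ by \cite{Br} (see \cite[\S7.4]{Geo}).
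\end{proof}

Beyond standard algebraic number theory, we need one arithmetic fact.

\begin{thm}[\cite{Vas,Lie}]\label{vas}
Let $\cO$ be a ring of $S$-integers in a number field, with infinitely many units. The elementary matrices whose off-diagonal entries lie in a given nonzero ideal generate a subgroup of finite index in $\SL_2(\cO)$.
\end{thm}

\section{The groups}\label{groups}

The work of the later sections goes into the following statement.

\begin{thm}\label{arith}
Let $K\subset\R$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\cO$ the ring of $S$-integers. Let $\Gamma\le\PGL_2^+(K)$ contain $\PSL_2(\Z)$ and be commensurable with $\PSL_2(\cO)$. Suppose either that $E=\Gamma_\infty$, or that $K=\Q$ and $E\le\Gamma$ is an infinite cyclic group of translations. Then, in both the continuous and the smooth case, the group $G$ of admissible homeomorphisms of $I$ whose germs at both ends lie in $E$ has type $F_\infty$.
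\end{thm}

In this section we assume Theorem \ref{arith} and derive the results of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Assume (4). Then $K$ is a number field, and the ring generated by $A$ and the integers of $K$ is a ring $\cO$ of $S$-integers. It is a finitely generated $A$-module, so $A$ contains a nonzero ideal of $\cO$. Hence $\PSL_2(A)$ has finite index in $\PSL_2(\cO)$. It also has finite index in $\PGL_2^+(A)$, because $A^\times$ is finitely generated. Theorem \ref{arith} with $E=\Gamma_\infty$ gives (3). Clearly (3) implies (2) and (2) implies (1).

Assume (1). The pieces of finitely many generators lie in $\PGL_2(A_0)$ for some finitely generated subring $A_0\subseteq A$, and then so do the pieces of all elements of $G$. Since $G$ contains $t+\alpha$ for every $\alpha\in A$, we get $A=A_0$.

Similarly, all breakpoints of elements of $G$ lie in finitely many $\Gamma$-orbits. On the other hand, every $b\in K$ is a breakpoint. To see this, note that if $x\in A^2$ spans the line corresponding to a point of $B$, then $z\mapsto z+\det(x,z)x$ is a parabolic element fixing that point. So the subgroup generated by the groups $U_b$ is flexible in the smooth case. By Lemma \ref{extend} there is a $C^1$ admissible homeomorphism of $[b,+\infty]$ with a nontrivial parabolic germ at $b$ and trivial germ at $+\infty$. Extending it by the identity gives an element of $G$ which breaks at $b$.

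Thus $B$ is the union of the orbits of finitely many $b_1,\dots,b_m\in K$. Put $A'=A[b_1,\dots,b_m]$. Every line in $K^2$ is then spanned by a unimodular vector of $(A')^2$, so every ideal of $A'$ with two generators is principal. Being noetherian, $A'$ is a principal ideal domain. But a finitely generated domain of characteristic $0$ has Krull dimension one more than its transcendence degree over $\Q$. Hence $K$ is algebraic, and (4) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{embed}]
Represent the pieces of the generators by matrices of determinant $1$; their entries are still algebraic. Each breakpoint is fixed by the quotient of two distinct pieces, so it is algebraic too. Apply Theorem \ref{main} to the ring generated by these entries and breakpoints.
\end{proof}

\begin{remark}\label{sharp}
For real $\theta>0$, let $\gc_\theta(t)=\theta\gc(t/\theta)$. If $s>0$ is dyadic, the conjugate of $\gc$ by $t+s$ commutes with $\gc_\theta$ exactly when $s\ge\theta$. The marked groups $\langle t+1,2t,\gc,\gc_\theta\rangle$ are therefore pairwise distinct. Only countably many of them can embed in finitely presented groups.
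\end{remark}

The first assertion of Theorem \ref{ends} is a case of Theorem \ref{arith}. It remains to identify the two groups named there. Let $T$ be the Bruhat--Tits tree of $\PGL_2(\Q_2)$, with edges of length $1$. Let $o$ be the vertex whose stabilizer in $\PGL_2^+(\Z[1/2])$ is $\PSL_2(\Z)$. Each point of $\Q\cup\{\infty\}$ is an end of $T$, and so lies in one of the three \emph{directions} at any vertex. The rational points in a given direction are dense in $\R$.

\begin{prop}
The group $G_0$ consists of all elements of $\PP(\PGL_2^+(\Z[1/2]))$ which are integer translations near $\pm\infty$.
\end{prop}

\begin{proof}
Let $g$ be such an element. We induct on $D=\max_x d(o,g_xo)$. If $D=0$, then $g\in F$. Otherwise, cut the bounded set of points $gx$ with $g_xo\ne o$ into finitely many intervals $J=\gamma[0,1]$, with $\gamma\in\PSL_2(\Z)$, on each of which $g_xo$ is constant. The points $\gamma(0)$, $\gamma(1/2)$, $\gamma(1)$ lie in the three different directions at $o$. After splitting $J$ at $\gamma(1/2)$ if necessary, we may therefore assume that an endpoint of $J$ lies in the direction of $g_xo$.

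By Lemma \ref{extend}, some $h\in F$ equals $\gamma$ on $[0,1]$. The map $h\gc h^{-1}$ is supported on $J$. Its piece on $J$ translates by one edge the geodesic of $T$ which joins the endpoints of $J$, and this geodesic contains $o$. So this piece or its inverse moves $g_xo$ closer to $o$. Multiplying $g$ on the left by one such map for each $J$ decreases $D$.
\end{proof}

\begin{prop}
Let $\tau(t)=t+1/2$. The group $\Lambda=\langle\tau,\gb\rangle$ consists of the elements of $\PP^1(\PSL_2(\Z[1/2]))$ whose germs at $-\infty$ and $+\infty$ are $t+m$ and $t+n$ with $m,n\in\frac12\Z$ and $m-n\in\Z$.
\end{prop}

\begin{proof}
Clearly $\Lambda$ contains $F$ and is contained in the group described. It suffices to show that $\Lambda$ contains each $g\in\PP^1(\PSL_2(\Z[1/2]))$ with integer translations as germs at $\pm\infty$.

All step functions below have finitely many jumps, at rational points. Call a step function $w$ from $\R$ to the vertices of $T$ \emph{balanced} if, at each jump $b$, the vertices $w(b-)$ and $w(b+)$ lie on one horocycle centered at $b$. For a jump between two neighbors of a vertex, this says that $b$ lies in the third direction. The group $\PP^1(\PSL_2(\Z[1/2]))$ acts on balanced functions by $(hw)(hx)=h_xw(x)$. The image under $g$ of the constant function $o$ is balanced, has values at even distance from $o$, and equals $o$ near $\pm\infty$. We will show that $\Lambda$ carries every such $w$ to the constant $o$. This suffices, because the stabilizer of that constant is $F$.

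Let $o'$ be the neighbor of $o$ in the direction of $\infty$. Its neighbors are $o$, $\tau o$, and a vertex $o''$, and $\tau$ fixes $o'$ and $o''$. The group $\Gamma_0(2)$ fixes $o$ and $o'$, and its two cusps are the two sides of the edge $oo'$. The group $\Gamma_0(4)$, a conjugate of $\Theta$, fixes the neighbors of $o'$, and its three cusps are the directions at $o'$. The parabolic $\sigma=t/(1-2t)\in\Gamma_0(2)$ exchanges $\tau o$ and $o''$. Both groups are flexible.

Let $\Delta$ be one of these two groups. Suppose that $\gamma:\R\to\PSL_2(\Z)$ is a step function, equal to $1$ near $\pm\infty$, such that $\gamma(b-)b$ and $\gamma(b+)b$ lie in one cusp of $\Delta$ at each jump $b$. Then
\begin{equation}\label{straighten}
\text{there is an $h\in F$ with $h_x\in\Delta\gamma(x)$ for all but finitely many $x$.}
\end{equation}
Indeed, choose increasing images for the jumps in the appropriate cusps, and on each step follow $\gamma$ by a piecewise $\Delta$ map given by Lemma \ref{extend}.

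Now let $\{p,p'\}=\{o,o'\}$. We claim that if $u$ is balanced, takes values among the neighbors of $p$, and equals $p'$ near $\pm\infty$, then some $h\in\Lambda$ carries $u$ to the constant $p'$. If $p=o$, choose $\gamma(x)$ depending only on $u(x)$, with $\gamma(x)u(x)=o'$ and with $\gamma=1$ where $u=o'$. At a jump $b$, both points $\gamma(b\pm)b$ lie on the $o$ side of the edge $oo'$. So \eqref{straighten} applies with $\Delta=\Gamma_0(2)$, and the resulting $h\in F$ works.

If $p=o'$, put $\gamma=\sigma$ where $u=\tau o$ and $\gamma=1$ where $u=o''$. Extend $\gamma$ over the intervals where $u=o$, with values in $\{1,\sigma\}$ and equal to $1$ near $\pm\infty$, so that all of its jumps lie in the direction of $o$ from $o'$. Then \eqref{straighten} with $\Delta=\Gamma_0(4)$ gives $k\in F$ such that $ku$ has values in $\{o,o''\}$ and equals $o$ near $\pm\infty$. The function $\tau ku$ has values in $\{\tau o,o''\}$. Apply \eqref{straighten} again, with $\gamma=\sigma$ exactly where this function is $o''$. We get $k'\in F$ for which $k'\tau ku$ is the constant $\tau o$. Then $h=\tau^{-1}k'\tau k$ proves the claim.

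Finally, suppose that $D=\max_x d(p,w(x))>0$. Where $d(p,w(x))=D$, let $u(x)$ be the neighbor of $p$ in the direction of $w(x)$. If this distance is $D$ on both sides of a jump $b$, then, as $w$ is balanced, either both or neither of $w(b\pm)$ lie in the direction of $b$ from $p$. So $u$ is balanced at $b$. On the remaining intervals $d(p,w(x))\le D-2$. There we extend $u$ to a balanced function with values among the neighbors of $p$ and equal to $p'$ near $\pm\infty$; this is possible because each direction is dense. Then $d(u(x),w(x))\le D-1$ everywhere. With $h$ as in the claim, $hw$ stays within distance $D-1$ of $p'$ and equals $o$ near $\pm\infty$. Exchanging $p$ and $p'$ and repeating, we reach $D=0$. By parity this happens with $p=o$.
\end{proof}

The conjugate of $\gb$ by $t/2$ has germs $t$ and $t+1/2$ at the two ends. So $\Lambda$ has index $2$ in the smooth group with $\Gamma=\PSL_2(\Z[1/2])$ and $E=\langle\tau\rangle$. This completes the deduction of Theorem \ref{ends}.

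\section{Short arcs}\label{arcs}

From now on the notation is that of Theorem \ref{arith}. The plan is to verify the hypothesis of Lemma \ref{dominate} in two steps. Section \ref{tilings} maps $\cE^{(n)}$ to a complex of tilings of $I$ by finitely many shapes. Section \ref{collapse} maps that complex to one with finitely many orbits of cells in each dimension. The present section supplies the shapes.

We first reduce to the case where $\Gamma$ is flexible. Every $U_b$ is nontrivial, by commensurability. The normal subgroup $N$ generated by the break groups contains $\PSL_2(\Z)$, as well as all elementary matrices over some nonzero ideal of $\cO$. If $\cO\ne\Z$, then $\cO$ has infinitely many units and Theorem \ref{vas} applies. So in all cases $N$ has finite index in $\Gamma$. For $g\in G$ the coset $g_xN$ does not depend on $x$, and this defines a homomorphism $G\to\Gamma/N$. Its kernel is the group associated with $N$ and $E\cap N$. We may therefore replace $\Gamma$ by $N$, which is flexible.

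By commensurability we may also represent the elements of $\Gamma$ by matrices over $\cO$ whose determinants lie in a fixed finite set. We will always do so.

Let $S'$ be $S$ without the place given by $K\subset\R$. For $\nu\in S'$, let $Y_\nu$ be the set of norms on $K_\nu^2$ having an orthogonal basis $e_1,e_2$ with $\|e_1\|\,\|e_2\|=|\det(e_1,e_2)|_\nu$. Here the norms are Euclidean or Hermitian if $\nu$ is archimedean, and ultrametric otherwise. Thus $Y_\nu$ is a hyperbolic space of dimension $2$ or $3$, or the Bruhat--Tits tree \cite{GI}. Put $Y=\prod_{\nu\in S'}Y_\nu$, fix a base point $o\in Y$, and write $\|\cdot\|_{y,\nu}$ for the $\nu$-coordinate of $y$. The group $\Gamma$ acts on $Y$ by
\[
\|x\|_{\gamma y,\nu}=|\det\gamma|_\nu^{1/2}\,\|\gamma^{-1}x\|_{y,\nu},
\]
preserving the metric $d(y,y')=\sup_{\nu,\,x\ne0}\big|\log\|x\|_{y,\nu}-\log\|x\|_{y',\nu}\big|$. We have Hadamard's inequality
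\begin{equation}\label{hadamard}
|\det(x,x')|_\nu\le\|x\|_{y,\nu}\|x'\|_{y,\nu}.
\end{equation}
It follows that the set of $y$ at which two given independent vectors have all their norms at most $1$ is bounded.

Define
\[
\Omega_y=\{x\in\cO^2\setminus\{0\}:\|x\|_{y,\nu}\le1\text{ for all }\nu\in S'\},
\]
viewed as a subset of $\R^2$. It will play the role of $\Z^2\setminus\{0\}$. We identify points of $B$ with lines in $K^2$. Recall that $\cO$ is a lattice in $\prod_{\nu\in S}K_\nu$. In particular, by Minkowski's theorem, there are nonzero $u\in\cO$ which are as small as we like at all places of $S'$.

\begin{lem}\label{omega}
There is a constant $C_0\ge1$ such that the following hold for all $y\in Y$.
\begin{enumerate}
\item $\Omega_y$ meets every bounded subset of $\R^2$ in a finite set, and it meets every line $b\in B$.
\item If $x,x'\in\Omega_y$ are independent, then $|\det(x,x')|\ge1$.
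\item An open ellipse centered at $0$ and disjoint from $\Omega_y$ has area at most $C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from discreteness and the existence of small $u$. Part (2) follows from \eqref{hadamard} and the product formula. For (3), shrink the ellipse by a factor of $2$ and take its product with the balls of radius $1/2$ of the norms $\|\cdot\|_{y,\nu}$. The measures of these balls are bounded below independently of $y$. If the area is large, the product thus has measure greater than the covolume of $\cO^2$. Two of its points then differ by a nonzero lattice vector, which lies both in $\Omega_y$ and in the ellipse.
\end{proof}

Given $y$, let $\hat b$ be the shortest vector of $\Omega_y$ on the line $b$; it is defined up to sign. Put
\[
\lambda_y(a,c)=|\det(\hat a,\hat c)|.
\]
This is at least $1$ if $a\ne c$. If $a,b,c,e$ are distinct and in cyclic order, the Pl\"ucker identity gives the Ptolemy relation
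\begin{equation}\label{ptolemy}
\lambda_y(a,c)\lambda_y(b,e)=\lambda_y(a,b)\lambda_y(c,e)+\lambda_y(a,e)\lambda_y(b,c).
\end{equation}

\begin{lem}\label{distort}
For every $r$ there is a $C$ such that $\lambda_{y'}(\gamma a,\gamma c)\le C\lambda_y(a,c)$ whenever $\gamma\in\Gamma$ and $d(\gamma y,y')\le r$.
\end{lem}

\begin{proof}
If $x\in\Omega_y$, then $\|\gamma x\|_{y',\nu}\le e^r|\det\gamma|_\nu^{1/2}$. So $u\gamma\Omega_y\subseteq\Omega_{y'}$ for a nonzero $u\in\cO$ depending only on $r$. The map $u\gamma$ multiplies determinants by $u^2\det\gamma$, which takes finitely many values.
\end{proof}

\begin{lem}\label{deriv}
Let $x$ span $b\in B$, and let $r>0$. Consider the $\eta\in\Gamma_b$ for which there is a $y$ with $\big|\log\|x\|_{\eta y,\nu}-\log\|x\|_{y,\nu}\big|\le r$ for all $\nu\in S'$. These $\eta$ lie in finitely many cosets of $U_b$.
\end{lem}

\begin{proof}
If $\kappa\in K$ is the derivative of $\eta$ at $b$, then $\|x\|_{\eta y,\nu}=|\kappa|_\nu^{1/2}\|x\|_{y,\nu}$. A power of $\eta$ lies in $\PSL_2(\cO)$, so $\kappa$ is a unit of $\cO$. It is bounded above and below at the places of $S'$, and hence at all places of $S$ by the product formula. This leaves finitely many values for $\kappa$.
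\end{proof}

Fix increasing sequences of finite sets $P_r\subset B$ and $D_r\subset\Gamma$, indexed by the positive integers, with unions $B$ and $\Gamma$ and with $1\in D_1$. Let $\cA_r$ be the set of arcs with distinct endpoints in $P_r$. An \emph{$r$-chart at $y$} is a restriction $\gamma|M$ with $\gamma\in\Gamma$, $M\in\cA_r$, and $d(\gamma o,y)\le r$.

\begin{lem}\label{charts}
\begin{enumerate}
\item For every $\ell$ there is an $r$ such that, for all $y$, every arc $[a,c]$ with $a\ne c$ and $\lambda_y(a,c)\le\ell$ is the image of an $r$-chart at $y$.
\item For all $r$ and $\ell$ there is an $s$ with the following property. If $\gamma|M$ and $\gamma'|M'$ are $r$-charts at $o$, and $\lambda_o\le\ell$ on all pairs among the endpoints of their images, then $\gamma^{-1}\gamma'\in D_s$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The matrix $m$ with columns $\hat a,\hat c$ has determinant bounded at all places of $S$, so there are finitely many possible determinants $\delta$. Two matrices over $\cO$ of determinant $\delta$ which are congruent modulo $\delta$ differ by left multiplication by an element of $\SL_2(\cO)$, and $\cO/\delta\cO$ is finite. By commensurability, $m=\gamma m_0$, where $\gamma\in\SL_2(\cO)$ represents an element of $\Gamma$ and $m_0$ comes from a finite list depending only on $\ell$. Thus $\gamma^{-1}[a,c]$ comes from a finite list. The columns of $m_0$ have norms at most $1$ at $\gamma^{-1}y$, so $d(\gamma^{-1}y,o)$ is bounded.

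(2) Put $\eta=\gamma^{-1}\gamma'$. There are finitely many choices for $M$ and $M'$. By Lemma \ref{distort}, if $b$ is an endpoint of $\eta M'$, then $\lambda_o(b,\cdot)$ is bounded at both endpoints of $M$. Hence $\hat b$ lies in a bounded set, and there are finitely many possibilities for $\eta M'$. Two choices of $\eta$ with the same $M'$ and $\eta M'$ differ by an element which fixes both endpoints of $M'$ and moves $o$ by at most $4r$. There are finitely many such elements by Lemma \ref{deriv}, since a parabolic has only one fixed point.
\end{proof}

The next lemma is our substitute for Farey subdivision.

\begin{lem}\label{delaunay}
Let $y\in Y$ and let $M$ be an arc with distinct endpoints. There are an arc $M^*\supseteq M$ with distinct endpoints and finite sets $V_0\subset V_1\subset\cdots$ with union $B\cap M^*$ such that:
\begin{itemize}
\item $V_0$ is the set of endpoints of $M^*$, and $V_{m+1}\setminus V_m$ is a single point;
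\item $\lambda_y(a,c)\le C_0$ whenever $a$ and $c$ are consecutive in some $V_m$.
\end{itemize}
\end{lem}

\begin{proof}
For $a\ne c$, call $[a,c]$ \emph{Delaunay} if some positive definite quadratic form $Q$ satisfies $Q\ge1$ on $\Omega_y$ and $Q(\hat a)=Q(\hat c)=1$. In that case $[c,a]$ is Delaunay too, and $\lambda_y(a,c)\le C_0$ by Lemma \ref{omega}(3). Delaunay arcs exist: inflate a disc until it touches $\Omega_y$, and then stretch it orthogonally to the point of contact until it touches a second line's worth of $\Omega_y$.

Every Delaunay arc $[a,c]$ splits into two Delaunay arcs. Choose signs so that $[a,c]$ corresponds to the cone spanned by $\hat a$ and $\hat c$. In this basis $Q=s^2+t^2-2\theta st$ with $|\theta|<1$. Increasing $\theta$ lowers $Q$ only where $st>0$, and the area of $\{Q<1\}$ tends to infinity as $\theta\to1$. By Lemma \ref{omega} there is a largest $\theta<1$ for which $Q\ge1$ on $\Omega_y$, and for this $\theta$ we have $Q(\hat b)=1$ for some $b$ interior to $[a,c]$. Then $[a,b]$ and $[b,c]$ are Delaunay.

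Next, fix a Delaunay arc and a point $b\in B$ in its interior, and repeatedly split the piece containing $b$. We claim that $b$ eventually becomes an endpoint. As long as $b$ is interior to the current piece $[a,c]$, we have $\hat b=\alpha\hat a+\beta\hat c$ with
\[
\alpha=\frac{\lambda_y(b,c)}{\lambda_y(a,c)}\ge\frac1{C_0},\qquad
\beta=\frac{\lambda_y(a,b)}{\lambda_y(a,c)}\ge\frac1{C_0}.
\]
All three vectors lie in the cone of the initial arc, which is closed and contains no line. So $\hat a$ and $\hat c$ stay in a bounded set. Only finitely many pieces can therefore occur, which proves the claim.

Enumerating $B$, we obtain sets $V_m$ as required whenever $M^*$ is Delaunay. Applying this to a Delaunay arc and to its complement, we can subdivide the circle into Delaunay arcs so that both endpoints of $M$ are division points. Let $M^*$ be the complementary arc of a piece whose interior is disjoint from $M$.
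\end{proof}

\section{Tilings}\label{tilings}

A \emph{tile} is an admissible homeomorphism $\phi:M\to J$. We call $M$ its \emph{model} and $J$ its \emph{support}. A \emph{tiling} of an arc is a finite sequence of tiles whose supports, in order, subdivide the arc. The endpoints of the supports are its \emph{cut points}. The group $G$ acts freely on the tilings of $I$ by composition.

For tilings $v,w$ of one arc, write $v\le_r w$ if every tile of $w$ has the form $\phi\circ\gamma|M'$, where $\phi$ is a tile of $v$ and $\gamma\in D_r$. An \emph{$r$-chain} is a sequence $(v_0,\dots,v_k)$ of tilings with $v_i\le_r v_j$ whenever $i\le j$. For an arc $M$ with distinct endpoints, let $C_r(M)$ be the simplicial set of $r$-chains of tilings of $M$ by $r$-charts at $o$. We will not distinguish between a simplicial set and its realization.

\begin{lem}\label{contract}
For every $r$ there is an $s\ge r$ such that, for all $M$, every finite subcomplex of $C_r(M)$ is null-homotopic in $C_s(M)$.
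\end{lem}

\begin{proof}
Write $\lambda=\lambda_o$, and take $M^*$ and $V_m$ from Lemma \ref{delaunay} with $y=o$. For a vertex $w$ of $C_r(M)$, let $\Pi(w,m)$ be the subdivision of $M$ by the cut points of $w$ together with $V_m\cap M$.

Suppose that $w\le_r w'$ are vertices of $C_r(M)$ and that $m'\in\{m,m+1\}$. A piece $J$ of $\Pi(w,m)$ has the form $J_1\cap J_2$, where $J_1$ is the support of a tile $\gamma|M_1$ of $w$ and $J_2$ is a piece of the subdivision $V_m$. Let $Q_1$ be the set of cut points of $w'$ in $J_1$, and let $Q_2=V_{m'}\cap J_2$. Since $Q_1\subseteq\gamma D_rP_r$, Lemma \ref{distort} shows that $\lambda\le\ell$ on pairs from $Q_1$, for some $\ell\ge1$ depending only on $r$. On pairs from $Q_2$ we have $\lambda\le C_0$. We claim that
\begin{equation}\label{overlay}
\lambda(a,b)\le C_0\ell\quad\text{for all }a,b\in(Q_1\cup Q_2)\cap J.
\end{equation}
We may assume that $a\in Q_1\setminus Q_2$ and $b\in Q_2\setminus Q_1$. Then $a$ is interior to $J_2$ and $b$ is interior to $J_1$. Suppose that $a<b$ in $M^*$; the other case is symmetric. If $b'$ is the left endpoint of $J_2$ and $a'$ is the right endpoint of $J_1$, then $b'<a<b<a'$. By \eqref{ptolemy},
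\[
\lambda(a,b)\le\lambda(a,b)\lambda(b',a')\le\lambda(b',b)\lambda(a,a')\le C_0\ell .
\]

By Lemma \ref{charts}(1), there is an $r_1\ge r$ for which we can choose, once and for all, an $r_1$-chart at $o$ onto each arc $[a,c]$ with $a\neq c$ and $\lambda(a,c)\le C_0\ell$. Let $\Phi_m(w)$ be the tiling given by the chosen charts onto the pieces of $\Pi(w,m)$. Note that $\Pi(w,0)$ is the subdivision underlying $w$. By \eqref{overlay} and Lemma \ref{charts}(2), there is an $s\ge r_1$, depending only on $r$, such that $w\le_rw'$ implies
\[
w\le_s\Phi_0(w'),\qquad \Phi_m(w)\le_s\Phi_m(w'),\qquad \Phi_m(w)\le_s\Phi_{m+1}(w').
\]
So each $\Phi_m$ is a simplicial map $C_r(M)\to C_s(M)$, and consecutive terms of the sequence $\mathrm{id},\Phi_0,\Phi_1,\dots$ are simplicially homotopic. Given a finite subcomplex, $V_m$ contains the cut points of all its vertices when $m$ is large. Then $\Phi_m$ is constant on it.
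\end{proof}

Since $\Gamma$ acts on $Y$, the group $G$ acts on suitable $Y$-valued functions. For $b\in B$ spanned by $x$, put $Y_b=Y\times Y$ in the continuous case, and
\[
Y_b=\{(y,y')\in Y\times Y:\|x\|_{y,\nu}=\|x\|_{y',\nu}\text{ for all }\nu\in S'\}
\]
in the smooth case. In either case $Y_b$ contains the diagonal and is invariant under $R_b\times R_b$. If $E=\Gamma_\infty$, put $Y_E=Y$. Otherwise $Y$ is a product of trees, in each of which the unipotent generator of $E$ has a fixed point. We then put $Y_E=\{y_*\}$, where $y_*$ is fixed by $E$.

A \emph{marking} is a function $f$ from $\R$ to $Y$, defined and continuous off a finite subset of $K$, which has one-sided limits satisfying
\[
(f(b-),f(b+))\in Y_b\quad(b\in K),\qquad f(\pm\infty)\in Y_E .
\]
We identify markings which agree off a finite set. The group $G$ acts on markings by $(gf)(gx)=g_xf(x)$, preserving the supremum metric. For finite $V\subset K$, let $\cM_V$ be the space of markings which are continuous off $V$. These spaces increase with $V$.

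\begin{lem}\label{markings}
Each $\cM_V$ is weakly contractible.
\end{lem}

\begin{proof}
On each interval of $\R\setminus V$, straighten $f$ to the geodesic between its limiting values. This deformation retracts $\cM_V$ onto a copy of $Y_E^2\times\prod_{b\in V}Y_b$. It remains to consider $Y_b$ in the smooth case, and we may do so one place at a time. If $Y_\nu$ is a hyperbolic space, use the upper half-space model with $b$ at infinity. The factor of $Y_b$ is then the convex set of pairs of points of equal height. If $Y_\nu$ is a tree, move both points toward the end $b$ at unit speed. This pushes any compact subset of the factor into the diagonal, which is a tree.
\end{proof}

A tile $\phi$ with support in $I$ is \emph{$r$-adapted} to a marking $f$ if its model lies in $\cA_r$ and $d(\phi_xo,f(\phi x))\le r$ for all but finitely many $x$. Let $X_r(f)$ be the simplicial set of $r$-chains of tilings of $I$ by tiles which are $r$-adapted to $f$, and let $X_r=\bigcup_fX_r(f)$. Observe that $gX_r(f)=X_r(gf)$, and that $X_r(f)\subseteq X_{r+1}(f')$ if $d(f,f')\le1$.

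\begin{lem}\label{fine}
There is an $r_0$ such that, for every marking $f$ and finite $V\subset K$, some vertex of $X_{r_0}(f)$ is cut at every point of $V$ and has tiles without breakpoints.
\end{lem}

\begin{proof}
Enlarge $V$ so that it is nonempty and so that, on each piece $J$ of the resulting subdivision of $I$, the function $f$ is continuous and stays within distance $1$ of some point $y$. By Lemma \ref{delaunay}, $J$ subdivides into arcs whose endpoints satisfy $\lambda_y\le C_0$. Tile these using Lemma \ref{charts}(1).
\end{proof}

\begin{lem}\label{local}
For all $r$ and $n$ there is an $s$ such that, for every marking $f$, every sphere of dimension at most $n$ in $X_r(f)$ is null-homotopic in $X_s(f)$.
\end{lem}

\begin{proof}
Let $v=(\phi_1,\dots,\phi_m)$ be a vertex of $X_r(f)$, with models $M_1,\dots,M_m$. Composing with the $\phi_i$ and concatenating embeds $\prod_iC_q(M_i)$ in $X_{r+q}(f)$, for any $q$. Call the image $C_q(v)$. By Lemma \ref{contract}, finite subcomplexes of $C_q(v)$ are null-homotopic in $C_{q'}(v)$, where $q'$ depends only on $q$.

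If a tile $\phi$ is $r$-adapted to $f$ and $\phi\circ\gamma|M'$ is $r'$-adapted to $f$, then $d(\gamma o,o)\le r+r'$. Consequently every simplex $\sigma=(v_0,\dots,v_k)$ of $X_r(f)$ lies in $C_{2r}(v_0)$, and
\begin{equation}\label{nested}
C_q(v_i)\subseteq C_{q+2r}(v_0)\qquad\text{for all $i$ and $q$.}
\end{equation}

We may assume that the sphere lies in a finite subcomplex $\Sigma$ of dimension at most $n$. Take $w$ from Lemma \ref{fine}, cut at all cut points of the vertices of $\Sigma$ and at the images of all breakpoints of their tiles. Then $w\in C_{r+r_0}(v)$ for every vertex $v$ of $\Sigma$.

We now build a homotopy from the inclusion of $\Sigma$ to the constant map $w$, one cell at a time. For a $k$-simplex $\sigma$ with first vertex $v_0$, it will map $\sigma\times[0,1]$ into $C_{q_k}(v_0)$, where $q_k$ depends only on $r$ and $k$. Put $q_{-1}=r+r_0$. By induction and \eqref{nested}, the boundary of $\sigma\times[0,1]$ is mapped into $C_{q_{k-1}+2r}(v_0)$. So the map extends over the cell with $q_k=(q_{k-1}+2r)'$. The homotopy takes place in $X_{r+q_n}(f)$.
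\end{proof}

Let $\cE$ be as in Lemma \ref{dominate}.

\begin{prop}\label{firstmap}
For every $n$ there are an $r$ and a $G$-map $\cE^{(n)}\to X_r^{(n)}$.
\end{prop}

\begin{proof}
Since $G$ acts freely on $\cE$, Lemma \ref{markings} lets us define an equivariant map $z\mapsto f_z$ from $\cE$ to the markings, sending each simplex continuously into some $\cM_V$. Subdivide $\cE^{(n)}$ equivariantly so that $d(f_z,f_{z'})\le1$ whenever $z$ and $z'$ lie in one simplex. This is possible because every open cover of the simplicial complex $G\backslash\cE^{(n)}$ has a subordinate subdivision.

By induction on $k\le n$ we find $s_k$ and a $G$-map on the $k$-skeleton of the subdivision which sends each simplex $\sigma$ into $X_{s_k}(f_z)$ for every $z\in\sigma$. For $k=0$, use Lemma \ref{fine}. For the inductive step, let $\sigma$ represent an orbit of $(k+1)$-simplices and fix $z\in\sigma$. The boundary of $\sigma$ is mapped into $X_{s_k+1}(f_z)$. By Lemma \ref{local}, the map extends over $\sigma$ inside $X_s(f_z)$, where $s\ge s_k$ depends only on $s_k$ and $n$. Take $s_{k+1}=s+1$. Finally, make the resulting map cellular.
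\end{proof}

\section{Collapsing the complex}\label{collapse}

Fix $r$ and $n\ge1$. The complex $X_r^{(n)}$ has infinitely many orbits of cells, because tilings can be arbitrarily long. We will enlarge it by allowing adjacent tiles to be merged, and then collapse the long tilings away.

First we record the data which determine the orbit of a tiling. Let $\phi,\psi$ be consecutive tiles, where the model of $\phi$ ends at $c$ and the model of $\psi$ begins at $a$. Their \emph{junction} is the triple $(c,a,\theta R_c)$, where $\theta=\psi_{a+}^{-1}\phi_{c-}$. A tiling of $I$ also has a junction at each end. At $-\infty$ it is $(a,E\phi_{a+})$, where $\phi$ is the first tile and its model begins at $a$. The junction at $+\infty$ is defined symmetrically. The following is immediate from the definitions.
\begin{quote}
$(*)$ Let $v$ be a tiling of $I$, and let $g$ be a homeomorphism of $I$ which is admissible on the support of each tile of $v$. Then $g\in G$ if and only if $v$ and $gv$ have the same junctions.
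\end{quote}

\begin{lem}\label{junctions}
There is a finite set $\cJ$ which contains all junctions of all vertices of $X_r$.
\end{lem}

\begin{proof}
There are finitely many choices for the endpoints of models, so we may fix them. In the continuous case they determine the interior junctions, and if $E=\Gamma_\infty$ they determine the end junctions.

Consider an interior junction in the smooth case, between tiles which are $r$-adapted to $f$ and meet at $b$. The pair $\phi_{c-}^{-1}(f(b-),f(b+))$ lies in $Y_c$, and its two entries are within distance $r$ of $o$ and of $\theta^{-1}o$ respectively. So if $x$ spans $c$, then $\log\|x\|_{\theta^{-1}o,\nu}$ is within $2r$ of $\log\|x\|_{o,\nu}$ for each $\nu\in S'$. If $\theta'$ arises in the same way, Lemma \ref{deriv} applies to $\theta^{-1}\theta'\in\Gamma_c$ with $y=\theta'^{-1}o$. Hence there are finitely many cosets $\theta U_c$.

Consider an end junction when $K=\Q$ and $Y_E=\{y_*\}$. If $\gamma$ and $\gamma'$ are two possible germs, then $\eta=\gamma'\gamma^{-1}$ fixes $\infty$ and moves $y_*$ by at most $2r$. The upper triangular matrix representing $\eta$ is therefore bounded at each prime in $S$, so its entries have bounded denominators. Its determinant lies in a finite set, so its diagonal entries do too. Thus $\eta(t)=\kappa t+\beta$, where $\kappa$ takes finitely many values and $\beta$ has bounded denominator. Such maps lie in finitely many cosets $E\eta$.
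\end{proof}

Next we describe a coarser cell structure. Let $\cT$ be the simplicial set of all finite sequences of tilings of $I$. A \emph{letter} of dimension $k$ is a sequence $(v_0,\dots,v_k)$ of tilings of one subarc of $I$, called its support, such that $v_i\ne v_{i+1}$ for all $i<k$ and no interior point is a cut point of every $v_i$. Letters of dimension $0$ are single tiles. Two letters are \emph{equivalent} if they differ by an admissible homeomorphism of their supports.

A \emph{word} is a sequence $w=e_1\cdots e_m$ of letters whose supports, in order, subdivide $I$. Its dimension is the sum of the dimensions $k_i$ of its letters. Concatenation defines a simplicial map
\[
\chi_w:\Delta_w=\Delta^{k_1}\times\cdots\times\Delta^{k_m}\to\cT .
\]
The \emph{vertices} of $w$ are the images of the vertices of $\Delta_w$. Call a simplex of $\Delta_w$ \emph{interior} if it projects onto every factor.

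Every simplex of $\cT$ is the image of exactly one interior simplex of exactly one $\Delta_w$. Indeed, its word $w$ is found by cutting at the common cut points and then deleting consecutive repetitions in each block. The words of the images of the other simplices of $\Delta_w$ will be called \emph{faces} of $w$. They arise by replacing some letters of $w$ by the letters of proper faces of them, and these new letters have smaller dimension. Thus $\cT$ is assembled from the balls $\Delta_w$, each attached along its boundary to the cells of the faces of $w$. The group $G$ permutes the words freely.

Call a pair $(\phi,\psi)$ of consecutive tiles \emph{legal} if both models have their endpoints in $P_r$ and the junction lies in $\cJ$. Here we allow models whose endpoints coincide. Two legal pairs with the same models and junction differ by a unique admissible homeomorphism, so there are finitely many classes of legal pairs.

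Suppose that $(\phi,\psi)$ is legal, that the model of $\phi$ begins at $a$, and that the model of $\psi$ ends at $c$. By Lemma \ref{extend} there is a tile $\phi*\psi$ with model $[a,c]$, whose support is the union of the two supports, and whose germs at the two ends are $\phi_{a+}$ and $\psi_{c-}$. Make this choice for one pair in each class, and extend it by the rule $(g\phi)*(g\psi)=g(\phi*\psi)$ for admissible $g$. The one-dimensional letter $\big((\phi,\psi),(\phi*\psi)\big)$ is called a \emph{merge}. Replacing $\phi,\psi$ by $\phi*\psi$ in a tiling does not change the other junctions.

Let $\cL$ be the set of letters equivalent to one of the following:
\begin{itemize}
\item a tile whose model has its endpoints in $P_r$;
\item a merge;
\item a letter in the word of a simplex of $X_r^{(n)}$.
\end{itemize}
A letter of the third kind is supported on a single tile $\phi$ of the first vertex of that simplex. All of its tiles have the form $\phi\circ\gamma|M'$ with $\gamma\in D_r$ and $M'\in\cA_r$. Hence $\cL$ has finitely many equivalence classes. It is also closed under passing to the letters of faces.

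Call a word \emph{legal} if its letters lie in $\cL$ and all junctions of its vertices lie in $\cJ$. Faces of legal words are legal, so the cells of the legal words form a $G$-invariant subcomplex $Z$ of $\cT$. If $w$ is the word of a simplex of $X_r(f)$, then the vertices of $w$ consist of tiles which are $r$-adapted to $f$. So Lemma \ref{junctions} gives $X_r^{(n)}\subseteq Z$.

\begin{prop}\label{secondmap}
There is a $G$-map from $Z$ to a free $G$-CW complex $W$ with finitely many orbits of cells in each dimension.
\end{prop}

\begin{proof}
Let $w=e_1\cdots e_m$ be legal. Say that an index $i$ is \emph{active} if either
\begin{itemize}
\item[($\alpha$)] $e_i$ and $e_{i+1}$ are both tiles, or
\item[($\beta$)] $e_i$ is a merge and is not immediately preceded by a tile.
\end{itemize}
If no index is active, call $w$ \emph{essential} and put $i(w)=0$. Otherwise let $i(w)$ be the least active index, and call $w$ \emph{redundant} in case ($\alpha$) and \emph{collapsible} in case ($\beta$).

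An essential word of dimension $k$ has at most $2k+1$ letters. By $(*)$, the orbit of a word is determined by the classes of its letters and the junctions of its first vertex. So there are finitely many orbits of essential words in each dimension.

If $w$ is redundant and $i=i(w)$, let $w^+$ be obtained by replacing $e_ie_{i+1}$ with their merge. This word is legal. Since $e_i$ is not immediately preceded by a tile, $w^+$ is collapsible and $i(w^+)=i$. Splitting the merge at the least active index reverses this operation. So $w\mapsto w^+$ is an equivariant bijection from the redundant words to the collapsible words.

We now order the words. Let $\mu(w)=(m_n,\dots,m_1)$, where $m_k$ is the number of letters of $w$ which have dimension $k$ and are not merges. Let $j(w)$ be the number of merges, and let $l(w)$ be the number of letters which are tiles plus $2j(w)$. The \emph{rank} of an essential or redundant word $w$ is
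\[
\big(\mu(w),\ j(w),\ l(w),\ i(w)\big),
\]
and $w^+$ is given the rank of $w$. Ranks are well ordered lexicographically. Note that $\mu(w^+)=\mu(w)$ and $l(w^+)=l(w)$.

A face of any word has either smaller $\mu$, or the same $\mu$ and fewer merges. So the faces of an essential or redundant word have smaller rank. We claim that if $w$ is redundant, then every face $w'\ne w$ of $w^+$ has smaller rank than $w$. This is clear unless $w'$ arises by replacing exactly one merge of $w^+$, say in position $p$, by one of its two ends. If the merge is replaced by a single tile, then $j(w')=j(w)$ and $l(w')<l(w)$. If it is split, there are three cases.
\begin{itemize}
\item If $p=i(w)$, then $w'=w$.
\item If $p>i(w)$, then $w'$ is collapsible, and the second entry of its rank is $j(w)-1$.
\item If $p<i(w)$, then the merge was immediately preceded by a tile. So $w'$ is redundant, with the same $\mu$, $j$, and $l$ as $w$, and $i(w')=p-1<i(w)$.
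\end{itemize}
This proves the claim.

We construct $W$ and the map together by transfinite induction on rank, one orbit at a time. Suppose that $w$ is essential of dimension $k$. The map is already defined on the boundary of $\Delta_w$. Attach a free orbit of $k$-cells to $W$ along a cellular approximation of this boundary map, and extend the map over the orbit of $\Delta_w$. Suppose instead that $w$ is redundant. Then $\Delta_w$ is a facet of the convex polytope $\Delta_{w^+}$. By the claim, the cells of $w$ and $w^+$ are added by attaching this polytope along the union of its other facets, where the map is already defined. The polytope retracts onto that union, so the map extends without any change to $W$. In the end $W$ has one orbit of cells for each orbit of essential words.
\end{proof}

For each $n\ge1$, Propositions \ref{firstmap} and \ref{secondmap} give $G$-maps
\[
\cE^{(n)}\longrightarrow X_r^{(n)}\subseteq Z\longrightarrow W .
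\]
By Lemma \ref{dominate}, $G$ has type $F_n$. This proves Theorem \ref{arith}, and with it Theorems \ref{main} and \ref{ends} and Corollary \ref{embed}.

\end{document}
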